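# Triple product integrals with a theta function and Weyl differencing for Rankin–Selberg *L*-functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n$ we prove the bound $C^{1/4-1/(12n)+\epsilon}$ for the central value of the Rankin–Selberg $L$-function of two level one cusp forms on $GL(n)$, when the spectral parameters are in generic position. Both forms may vary. We obtain the same exponent for the integral of two automorphic forms against a theta function on a definite unitary group. The proofs use no amplifier and no bound towards the Ramanujan conjecture.

## 1. Introduction

**1.1. Triple product integrals containing a theta function.** Let $U$ and $F$ be Maass cusp forms of weights $0$ and $1/2$. Biró [Bi] found an exact formula for spectral averages of products of two integrals of the form
$$\int U(4z)\,y^{1/4}\theta(z)\,\overline{F(z)}\,d\mu_z .$$
The absolute square of such an integral is essentially a central value of a $GL(3)\times GL(2)$ $L$-function. His formula depends on the fact that $|\theta|^2$ can be computed explicitly, which was exploited also by Nelson [N1]. A principal use of reciprocity formulas of this kind is to prove subconvex bounds, see e.g. [G-H-L-N].

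Integrals of two automorphic forms against a theta function exist in every rank. On $GL(n)$ the theta function is $\sum_{m\in\mathbf Z^n}f(mg)$, and one gets the Rankin–Selberg integral for $GL(n)\times GL(n)$. On unitary groups one gets the Fourier–Jacobi periods. We show that the theta factor makes it possible to apply Weyl differencing to these integrals in $n$ directions at once.

The subconvex bounds in the literature that hold in arbitrary rank come from amplification on the pairs $U(n+1)\times U(n)$ and $GL(n+1)\times GL(n)$. After the work of Blomer and Buttcane [B-B] on $GL(3)$, Nelson [N2] proved the bound $C^{1/4-\delta}$ for $U(n+1)\times U(n)$ with any
$$\delta<1/(8n^5+28n^4+42n^3+36n^2+14n),$$
where $C$ is the analytic conductor. He treated standard $L$-functions in [N3]. See [M] and [H-N] for other aspects.

**1.2. Necessary notations.** Fix $n\ge2$ and $c>0$, and put $d=n(n-1)/2$. Let $\pi,\pi'$ be unitary cuspidal automorphic representations of $GL(n)$ over $\mathbf Q$, unramified at every prime. Write the infinitesimal characters of $\pi_\infty,\pi'_\infty$ as $(i\lambda_1,\dots,i\lambda_n)$ and $(i\lambda_1',\dots,i\lambda_n')$. We denote by $L(s,\pi\times\tilde\pi')$ the finite part of the Rankin–Selberg $L$-function.

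We say that the pair satisfies *Condition* $G_T$ if $\pi_\infty$ is induced from a unitary character of the Borel subgroup, so that the $\lambda_j$ are real, and
$$|\lambda_j|,\ |\lambda'_j|\le T,\qquad |\lambda_j-\lambda_k|\ge cT\quad(j\ne k),\qquad |\lambda_j-\lambda'_k|\ge cT\quad(\text{all }j,k).\tag{1.1}$$
Then $C\asymp T^{n^2}$, and the convexity bound is $T^{n^2/4+\epsilon}$.

**CONVENTION.** Throughout, $T$ is sufficiently large and
$$R:=T^{1/3}.$$
The letter $B$ denotes an arbitrarily large fixed number. Implied constants may depend on $n,c,\epsilon,B$.

**1.3. The main result.**

**THEOREM 1.1.** *If $(\pi,\pi')$ satisfies Condition $G_T$, then*
$$L(1/2,\pi\times\tilde\pi')\ll T^{\frac{n^2}4-\frac n{12}+\epsilon}.$$
*Equivalently, $L(1/2,\pi\times\tilde\pi')\ll C^{\frac14-\frac1{12n}+\epsilon}$.*

**1.4. Discussion of the main result.**

**REMARK 1.1.** The saving in the exponent of $T$ grows linearly with the rank. Setting $n=1$ in the formula gives Weyl's exponent $1/6$ for the Riemann zeta function. For $n=3$ we get $T^{2+\epsilon}$ in place of $T^{9/4+\epsilon}$. For $n=2$ stronger bounds are known in various ranges, see [J-M] and [W], so the interest of the theorem lies in $n\ge3$.

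**REMARK 1.2.** For a Hecke–Maass form for $SL(n,\mathbf Z)$ with the numbers $\operatorname{Re}\lambda_j$ distinct, unitarity forces the $\lambda_j$ to be real. Nothing beyond (1.1) is required of $\pi'_\infty$. In particular $\pi'$ may be any fixed form of level one, or it may vary with $\pi$. Twisting $\pi'$ by $|\det|^{-it}$ gives the same bound at $1/2+it$, provided the twisted pair satisfies (1.1).

We do not treat conductor dropping, which occurs in the problem of quantum unique ergodicity. The second condition in (1.1) also excludes the $t$-aspect for a fixed pair.

**REMARK 1.3.** Several ingredients have earlier sources.

- Estimating a triple product through test vectors adapted to a window of length $T^{1/3}$ goes back to Bernstein and Reznikov [B-R]; see also [B-J-N].
- Vectors localized on a coadjoint orbit, and their behaviour under the mirabolic subgroup, are central in [N-V] and [N3]. We need only an elementary version of that theory and prove it here.
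- Majorizing a theta sum by a count of lattice points is familiar from [Gö]. Exponential sums were applied to degenerate Eisenstein series in [Bl].

The new step is the way a bound for the theta function is transferred to the triple product, see Section 1.6.

**1.5. Statement of the unitary theorem.** Let $\mathbf G$ be the unitary group of an $n$-dimensional skew-Hermitian space over an imaginary quadratic field $E$, and assume that $K:=\mathbf G(\mathbf R)=U(n)$ is compact. Fix a Weil representation $\omega=\omega_\infty\otimes\omega_f$ and a Schwartz function $\Phi\in\omega_f$. Write $\theta_f$ for the theta function attached to $f\otimes\Phi$. After a complex conjugation if necessary,
$$\omega_\infty={\det}^b\otimes\mathcal F,\qquad \mathcal F=\bigoplus_{k\ge0}\operatorname{Sym}^k\mathbf C^n,$$
with an integer $b$.

Let $V_\lambda$ be the representation of $K$ of highest weight $\lambda$. Let $\pi,\pi'$ be automorphic representations of $\mathbf G$ with $\pi_\infty\otimes\det^b=V_\lambda$ and $\pi'_\infty=V_\mu$. A choice of smooth unit vectors in their finite parts gives isometric embeddings $v\mapsto\varphi_v$ of $V_\lambda$ and $V_\mu$ into $L^2(\mathbf G(\mathbf Q)\backslash\mathbf G(\mathbf A))$.

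By Pieri's rule, $V_\mu$ occurs in $V_\lambda\otimes\mathcal F$ exactly when
$$\mu_1\ge\lambda_1\ge\mu_2\ge\dots\ge\mu_n\ge\lambda_n,\tag{1.2}$$
and then it occurs once. Let $\Psi(v,f)\in V_\mu$ be the orthogonal projection of $v\otimes f$. There is a number $\gamma(\pi,\pi')$ such that
$$\int_{\mathbf G(\mathbf Q)\backslash\mathbf G(\mathbf A)}\varphi_v\,\theta_f\,\overline{\varphi_{v'}}=\gamma(\pi,\pi')\,\langle\Psi(v,f),v'\rangle.\tag{1.3}$$

**THEOREM 1.2.** *Assume that the numbers in (1.2) have absolute value at most $T$ and that consecutive ones differ by at least $cT$. Then*
$$\gamma(\pi,\pi')\ll T^{n/6}.$$
*The implied constant depends only on $\mathbf G,\omega,\Phi,c$.*

**REMARK 1.4.** Suppose that $\pi,\pi'$ are tempered, the vectors are factorizable, and all data are unramified outside a sufficiently large finite set $S$ of primes. Put
$$\mathcal L=\frac{L^S(1/2,\pi_E\times\tilde\pi'_E\otimes\chi)}{L^S(1,\pi,\mathrm{Ad})\,L^S(1,\pi',\mathrm{Ad})},$$
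where $\chi$ is the Hecke character attached to $\omega$. Let $I_p$ be the integral over $\mathbf G(\mathbf Q_p)$ of the product of the three local matrix coefficients. By the Ichino–Ikeda formula proved in [B-L-X], the absolute square of (1.3) is $\asymp_{\mathbf G,S}\mathcal L\,I_\infty\prod_{p\in S}I_p$.

Schur orthogonality gives $I_\infty=|\langle\Psi(v,f),v'\rangle|^2/\dim V_\mu$, and $\dim V_\mu\asymp T^d$. So if the local data at $S$ are fixed and the $I_p$ are nonzero, Theorem 1.2 gives
$$\mathcal L\ll T^{\frac{n^2}2-\frac n6}\asymp C^{\frac14-\frac1{12n}},$$
since now $C\asymp T^{2n^2}$.

**1.6. Outline of the proof of Theorem 1.1.** We use test functions $f_q$ supported in a box of side $1/R$ about a point $a\in\mathbf R^n$, and equal there to a bump function times $\prod x_j^{iRq_j}$. Their theta series are essentially quadratic Weyl sums in $n$ variables. We show that on average over $a$ they have square-root cancellation for all relevant $q$ simultaneously.

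We have no useful pointwise information on the two cusp forms. Instead we sum the Rankin–Selberg identity over $q$ and over about $R^d$ orthonormal vectors of $\pi$. The Casimir operators show that the matching vectors of $\pi'$ lie mostly in one space, again of dimension $O(R^d)$.

For different $q$ these matching vectors are almost orthogonal, because they are approximate eigenvectors of the diagonal torus with different eigenvalues. This needs $T/R^2\le R$, which determines $R$. The Cauchy–Schwarz inequality then loses nothing, and only weighted $L^2$-norms of the cusp forms remain.

**1.7. Structure of the paper.** Section 2 collects facts on automorphic forms. In Section 3 we estimate the theta series, and in Section 4 we prove the archimedean lemmas. Theorem 1.1 is proved in Section 5 and Theorem 1.2 in Section 6.

## 2. Automorphic preliminaries

**2.1. The Rankin–Selberg integral.** Let $G=GL(n,\mathbf R)$, with Lie algebra $\mathfrak g$ and matrix units $E_{jk}$. Let $\mathcal X=GL(n,\mathbf Z)\backslash\{g:|\det g|=1\}$. Let $N$ be the upper unipotent group and $\psi(u)=e(\sum u_{j,j+1})$, where $e(t)=e^{2\pi it}$.

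Elements of $\mathbf R^n$ are rows. For $x\ne0$ put $G_x=\{g:e_ng=x\}$. This is a coset of the mirabolic group $P=G_{e_n}$, so $N\backslash G_x$ inherits the right invariant measure of $N\backslash P$.

In Sections 2–5 we write $\pi,\pi'$ also for the Hilbert spaces of $\pi_\infty,\pi'_\infty$. A smooth vector $v$ has a Whittaker function $W_v$, and $\varphi_v$ denotes the level one cusp form whose $\psi$-Whittaker coefficient is $W_v$. We use the following standard facts ([J-S], [Ba]).

The invariant norm can be normalized so that, for every $x\neq0$, the map $v\mapsto W_v|_{G_x}$ extends to a unitary map of $\pi$ onto $L^2(N\backslash G_x,\psi)$. The same holds for $\pi'$. Hence there is a unitary map
$$J_x:\pi\to\pi'\tag{2.1}$$
commuting with the stabilizer of $x$ in $G$.

For $z>0$ we have $(\varphi_v\overline{\varphi_{v'}})(zg)=z^{i\tau}(\varphi_v\overline{\varphi_{v'}})(g)$ with a real $\tau$. For a Schwartz function $f$ put
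$$E(g,f,s)=\int_0^\infty z^{ns+i\tau}\sum_{0\ne m\in\mathbf Z^n}f(zmg)\,\frac{dz}z .$$
Then for $\operatorname{Re}s>1$, with a constant $c_n>0$,
$$\int_{\mathcal X}\varphi_v\overline{\varphi_{v'}}\,E(g,f,s)\,dg=c_nL(s,\pi\times\tilde\pi')\int_{\mathbf R^n}f(x)\int_{N\backslash G_x}W_v\overline{W_{v'}}\,|\det g|^{s-1}dg\,dx.\tag{2.2}$$

Taking $\pi'=\pi$ and the residue at $s=1$ shows that $\|\varphi_v\|^2$ is a constant times $\|v\|^2\operatorname{Res}_{s=1}L(s,\pi\times\tilde\pi)$. By [Li, Theorem 2 and its proof], this residue is $O(T^\epsilon)$, and so is $L(\sigma,\pi\times\tilde\pi)$ for fixed $\sigma>1$. The same holds for $\pi'$. Thus $v\mapsto\varphi_v$ extends to the Hilbert spaces $\pi$ and $\pi'$, and
$$\|\varphi_v\|_{L^2(\mathcal X)}\ll T^\epsilon\|v\|.\tag{2.3}$$

**2.2. The determinant as a differential operator.** We identify $X\in\mathfrak g$ with the linear function $Z\mapsto\operatorname{tr}(ZX)$ on matrices. For a homogeneous polynomial $p(Z)$ of degree $l$, let $\hat p\in U(\mathfrak g_{\mathbf C})$ be $(-i)^l$ times its symmetrization. In particular $\hat X=-iX$. The map $p\mapsto\hat p$ is $G$-equivariant.

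Let $D_x(Z)$ be the determinant with rows $x,xZ,\dots,xZ^{n-1}$. It has degree $d$ in $Z$, and we write $D_x=\sum_{|\alpha|=n}x^\alpha D^{(\alpha)}$.

**LEMMA 2.1.** *For a smooth vector $v$ and $g\in G_x$ we have $W_{\hat D_xv}(g)=\kappa\det(g)W_v(g)$, where $\kappa=\pm(2\pi)^d$ depends only on $n$.*

*Proof.* We have $D_{xg}(g^{-1}Zg)=\det(g)D_x(Z)$, that is, $\operatorname{Ad}(g)\hat D_{xg}=\det(g)\hat D_x$. This reduces the claim to $g=1$, $x=e_n$. It also shows that $\hat D_{e_n}$ has weight $\prod_{j<n}(t_j/t_{j+1})^j$ under the diagonal torus. This weight has height $d$.

Expand $\hat D_{e_n}$ in a Poincaré–Birkhoff–Witt basis with the positive root vectors on the left. The functional $v\mapsto W_v(1)$ kills every monomial containing a nonsimple positive root vector. Among the remaining monomials of degree at most $d$, only $\prod_jE_{j,j+1}^{\,j}$ has the required weight. Its coefficient is $(-i)^dD_{e_n}(\sum_jE_{j+1,j})=\pm(-i)^d$, and it multiplies $W_v(1)$ by $(2\pi i)^d$. The lemma is proved.

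**2.3. The mass in the cusp.** For $g\in\mathcal X$ let $\Lambda=\mathbf Z^ng$, with successive minima $b_1\le\dots\le b_n$. Let $b_1^*$ be the first minimum of the dual lattice $\Lambda^*$. Put
$$\operatorname{ht}(g)=b_1^{-n}+(b_1^*)^{-n}\gg1,\qquad \mathcal N(\rho)=\prod_j(1+\rho/b_j).$$
A ball of radius $\rho$ contains $O(\mathcal N(\rho))$ points of $\Lambda$.

By the theorems of Minkowski and Mahler [Ca], $\prod b_j\asymp1$ and the minima of $\Lambda^*$ are comparable to the numbers $1/b_j$. So $\mathcal N(1)\asymp\prod_{b_j<1}b_j^{-1}\asymp\prod_{b_j>1}b_j$, and $\mathcal N(1)$ has the same order of magnitude for $\Lambda$ and $\Lambda^*$. One of the last two products has at most $n/2$ factors. Therefore
$$\mathcal N(1)^2\ll\operatorname{ht}(g).\tag{2.4}$$

**LEMMA 2.2.** *Assume that $v\in\pi$ satisfies $\|\hat pv\|\ll_pT^{\deg p}$ for every $p$. Then for fixed $\sigma>1$,*
$$\int_{\mathcal X}|\varphi_v|^2\operatorname{ht}^\sigma\ll T^{d(\sigma-1)+\epsilon}.$$

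*Proof.* Apply (2.2) with $\pi'=\pi$, $v'=v$, $s=\sigma$ and a Gaussian $f$. Then $E(g,f,\sigma)\gg b_1^{-n\sigma}$. By Lemma 2.1,
$$\int_{N\backslash G_x}|W_v|^2|\det g|^{\beta}dg\ll(|x|^nT^d)^\beta$$
for even integers $\beta\ge0$. By Hölder's inequality this holds also for $\beta=\sigma-1$. This handles $b_1$. For $b_1^*$ use the form $\varphi_v({}^tg^{-1})$, which belongs to $\tilde\pi$ and satisfies the same hypothesis.

## 3. Estimates for the theta series

Define $r=(r_1,\dots,r_n)$ by
$$\prod_k\frac{z-\lambda'_k}{z-\lambda_k}=1-\sum_j\frac{r_j}{z-\lambda_j},\qquad\text{so that}\qquad r_j=-\frac{\prod_k(\lambda_j-\lambda'_k)}{\prod_{k\ne j}(\lambda_j-\lambda_k)}.\tag{3.1}$$
By unitarity the multiset $\{\lambda'_k\}$ is stable under complex conjugation, so the $r_j$ are real. By (1.1), $|r_j|\asymp T$. Let
$$Q=\{q\in\mathbf Z^n:|Rq-r|\le C_0R^2\},$$
where the constant $C_0$ will be chosen in Lemma 4.2.

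For $a\in[1,2]^n$, $q\in\mathbf Z^n$ and an amplitude $A\in C_c^\infty((-1,1)^n)$, define a function supported in the positive orthant by
$$f^A_{a,q}(x)=R^{n/2}A(s)e^{iq\cdot s},\qquad x_j=a_je^{s_j/R}.\tag{3.2}$$
All amplitudes will have derivatives bounded independently of $T$. We omit $A$ when $A(s)=\prod\eta(s_j)$, where $\eta\in C_c^\infty((-1,1))$ is a fixed real function with $\sum_{l\in\mathbf Z}\eta(s-l)^2=1$.

**LEMMA 3.1.** *Let $E_a^*(g)$ be the maximum of $|E(g,x^\alpha f_{a,q},1/2)|$ over $q\in Q$ and $|\alpha|=n$. Then*
$$\int_{[1,2]^n}E^*_a(g)^2\,da\ll T^\epsilon\operatorname{ht}(g)^{1+\epsilon}+T^{-B}\operatorname{ht}(g)^4 .$$

*Proof.* Write $f=x^\alpha f_{a,q}=\prod f_j(x_j)$, and let $\tilde f$ be its Fourier transform. Put
$$\theta(z)=z^{n/2}\sum_{x\in z\Lambda}f(x),\qquad\theta^*(z)=z^{-n/2}\sum_{0\ne w\in z^{-1}\Lambda^*}\tilde f(w).$$
Since $f(0)=0$, Poisson summation in the range $z\le R^{-2}$ continues $E(g,f,s)$ to $s=1/2$ and gives
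$$|E(g,f,1/2)|\ll\int_{R^{-2}}^\infty|\theta(z)|\frac{dz}z+\int_0^{R^{-2}}|\theta^*(z)|\frac{dz}z+R^n|\tilde f(0)|.\tag{3.3}$$
We will show that
$$\int_{[1,2]^n}\max_{q,\alpha}|\theta(z)|^2da\ll(\log T)^n\operatorname{ht}(g)\qquad(z\ge R^{-2}),\tag{3.4}$$
and then reduce $\theta^*$ to this case.

*(i) The range $R^{-2}\le z\le R^{-1}$.* Differencing and Poisson summation give
$$|\theta(z)|^2=\sum_{u\in z\Lambda}\ \sum_{w\in z^{-1}\Lambda^*}\ \prod_j\int f_j(x+u_j)\overline{f_j(x)}\,e(-w_jx)\,dx.\tag{3.5}$$
The $j$-th integral vanishes unless $u_j\ll1/R$. Its phase is $Rq_j\log(1+u_j/x)-2\pi w_jx$. On the support, the first derivative of the phase is
$$-(r_ju_j/a_j^2+2\pi w_j)+O(R),$$
and the higher derivatives are $O(R^2)$. Rescaling $x-a_j$ by $R$ and integrating by parts, we find that the integral is
$$\ll\left(1+|r_ju_j/a_j^2+2\pi w_j|/R\right)^{-B}.$$
This majorant is independent of $q$ and $\alpha$.

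Put $S_j=R+T|u_j|+|w_j|$. The integral of the majorant over $a_j\in[1,2]$ is
$$\ll(R/S_j)(1+S_j/R^2)^{-2}.$$
Indeed, if $|w_j|$ exceeds a large multiple of $R+T|u_j|$, this holds pointwise. Otherwise $S_j\asymp R+T|u_j|\ll R^2$, and we use $|r_j|\asymp T$.

Split the $S_j$ into dyadic ranges. Covering by unit cubes shows that the number of pairs $(u,w)$ in one range is
$$\ll\mathcal N(1)^2\prod_j\left(1+\frac{S_j}{Tz}\right)(1+S_jz).$$
For $S\ge R$ and our values of $z$,
$$\frac RS\left(1+\frac S{Tz}\right)(1+Sz)\le3+\frac S{R^2}.$$
Summing over the dyadic ranges and using (2.4), we get (3.4).

*(ii) The range $z\ge R^{-1}$.* Here we use only that $|f|\ll R^{n/2}$ and that $f$ is supported within $O(1/R)$ of $a$. The sum is empty unless $z\ll1/b_1$. Opening the square and integrating over $a$, we bound the left side of (3.4) by
$$\ll z^n\mathcal N(1/z)\,\mathcal N(1/(Rz)).$$
For $z\le1$ this is at most $\mathcal N(1)^2$. For $1\le z\ll1/b_1$ it is at most $z^n\mathcal N(1/z)^2$, which is a convex function of $\log z$. Its values at the endpoints are $\ll\mathcal N(1)^2+b_1^{-n}$. This proves (3.4).

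*(iii) The range $z\le R^{-2}$.* The second derivative test gives $\tilde f_j(w)\ll(R/T)^{1/2}$. If $\Delta=|2\pi w-r_j/a_j|$ exceeds a large multiple of $R^2$, integration by parts gives $\tilde f_j(w)\ll(\Delta/R)^{-B}$. Therefore, with $a_j^*=r_j/(2\pi Ta_j)$,
$$T^{n/2}|\tilde f(Tx)|\ll R^{n/2}\mathbf 1_{|x-a^*|\ll1/R}+T^{-B}(1+|x|)^{-2n}.\tag{3.6}$$
In particular the last term of (3.3) is negligible.

Put $z'=1/(Tz)\ge1/R$. Then $\theta^*(z)$ is $z'^{\,n/2}$ times the sum of $T^{n/2}\tilde f(Tx)$ over nonzero $x\in z'\Lambda^*$. The map $a\mapsto a^*$ has bounded image and Jacobian $\asymp1$. So the first term of (3.6) is covered by the argument of (ii), applied to $\Lambda^*$. The second term contributes to (3.3) at most
$$\ll T^{-B}R^{3n/2}\sum_{0\ne w\in\Lambda^*}|w|^{-2n}\ll T^{n-B}\operatorname{ht}(g)^2 .$$

Apart from this term, the relevant values of $z$ have logarithmic measure $O(\log T+\log(2+\operatorname{ht}(g)))$. The lemma follows from (3.3) and Minkowski's integral inequality.

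## 4. Important lemmas preparing the proof of Theorem 1.1

**4.1. Localized vectors.** Let $Z_0=\operatorname{diag}(\lambda_1,\dots,\lambda_n)$, and let $\mathfrak b$ be the algebra of upper triangular matrices. For $y\in\mathbf R^d$ let $n_y$ be the lower unipotent matrix with entries $y$. Restricting the functions of the induced model to these matrices realizes $\pi$ on $L^2(\mathbf R^d)$. In this model
$$\hat X=-i\partial_X+\operatorname{tr}(Z_0n_yXn_y^{-1})-i\beta_X(y).\tag{4.1}$$
Here $\partial_X$ is a real polynomial vector field and $\beta_X$ is a real polynomial, both independent of $\lambda$. The field $\partial_X$ vanishes at $y$ exactly when $X\in n_y^{-1}\mathfrak bn_y$.

Call $v$ *localized* if it is supported in $|y|_\infty\le1/R$ and $\|\partial^\nu v\|\ll_\nu R^{2|\nu|}$ for every multi-index $\nu$. By (4.1), the operators $R^{-2}(\hat X-\operatorname{tr}Z_0X)$ preserve this class. Hence for localized $v$ and $p$ of degree $l$,
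$$\hat pv=p(Z_0)v+T^lR^{-1}v_1\quad\text{with }v_1\text{ localized}.\tag{4.2}$$
For diagonal $X$ the middle term of (4.1) is constant and $\partial_X$ vanishes at $0$. So we have the stronger statement that
$$R^{-1}(\hat E_{jj}-\lambda_j)\ \text{ preserves the class of localized vectors.}\tag{4.3}$$

Fix $\eta_0\in C_c^\infty((-1/2,1/2)^d)$ of $L^2$-norm $1$ and put
$$v_k(y)=R^d\eta_0(R^2y-k),\qquad k\in\mathbf Z^d,\ |k|_\infty\le R/2 .$$
These $\asymp R^d$ unit vectors have disjoint supports. Every unit vector of their span $\mathcal S$ is therefore localized, with uniform constants.

**4.2. The local bilinear map.** Put $\varepsilon_0(g)=\det g/|\det g|^{1/2}$. For smooth $v\in\pi$ let $U_xv\in\pi'$ be the vector corresponding to the function $\varepsilon_0W_v$ on $G_x$. By Lemma 2.1 it is well defined, and $\|U_xv\|^2\ll\|v\|\|\hat D_xv\|$. From the definition,
$$U_{xh}=\varepsilon_0(h)\,\pi'(h)^{-1}U_x\,\pi(h)\qquad(h\in G).\tag{4.4}$$

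For $f\in C_c^\infty(\mathbf R^n\setminus\{0\})$ put $\Psi(v,f)=\int f(x)U_xv\,dx$. By (4.4),
$$\pi'(h)\Psi(v,f)=|\det h|\,\varepsilon_0(h)\,\Psi(\pi(h)v,f(\cdot\,h)).$$
So $\Psi(v,f)$ is smooth, and
$$\hat X\Psi(v,f)=\Psi(\hat Xv,f)+\Psi(v,\hat Xf),\qquad\text{where}\quad\hat E_{jk}f:=-i\left(x_j\partial_k+\tfrac32\delta_{jk}\right)f.\tag{4.5}$$

Let $v$ be localized and $x\in[1/2,3]^n$. By (4.2), $\|U_xv\|^2\ll T^d$ and
$$\|\hat D_xv-D_x(Z_0)v\|\ll T^d/R .$$
Moreover $|D_x(Z_0)|=\prod x_j\prod_{j<k}|\lambda_j-\lambda_k|\asymp T^d$. If $\|v\|=1$, Lemma 2.1 now gives
$$\|U_xv\|^2=\int_{N\backslash G_x}|\det g||W_v|^2=|D_x(Z_0)/\kappa|+O(T^d/R)\asymp T^d.$$

In the coordinates (3.2) we have
$$\Psi(v,f^A_{a,q})=R^{-n/2}\int e^{iq\cdot s}A(s)\,x_1\cdots x_n\,U_xv\,ds.\tag{4.6}$$
Put $\mathcal M=R^{-n}T^d$. By Parseval's identity, every localized $v$ satisfies
$$\sum_{q\in\mathbf Z^n}\|\Psi(v,f^A_{a,q})\|^2\ll\mathcal M,\qquad\text{and}\qquad\sum_{q\in\mathbf Z^n}\|\Psi(v,f_{a,q})\|^2\asymp\mathcal M\quad\text{if }\|v\|=1.\tag{4.7}$$

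**LEMMA 4.1.** *For $u\in\mathcal S$ and any $u'\in\pi'$,*
$$\sum_{q\in\mathbf Z^n}|\langle\Psi(u,f_{a,q}),u'\rangle|\ll\mathcal M^{1/2}\|u\|\|u'\|.$$

*Proof.* Let $\|u\|=1$ and $h_s=\operatorname{diag}(e^{s_j/R})$. By (4.4), the integrand of (4.6) equals $e^{iq\cdot s}\,\Xi(s)H(s)$, where
$$\Xi(s)=e^{i\lambda\cdot s/R}\pi'(h_s)^{-1},\qquad H(s)=A(s)\,x_1\cdots x_n\,\varepsilon_0(h_s)\,U_a\left(e^{-i\lambda\cdot s/R}\pi(h_s)u\right).$$
By (4.3) and (4.4), every derivative of $H$ has norm $O(T^{d/2})$.

Take $A_1\in C_c^\infty((-\pi,\pi)^n)$ equal to $1$ on $[-1,1]^n$. Expanding in a Fourier series gives
$$H(s)=A_1(s)\sum_{l\in\mathbf Z^n}e^{il\cdot s}H_l,\qquad\sum_l\|H_l\|\ll T^{d/2}.$$
Since $\Xi$ is a unitary representation of $\mathbf R^n$, we have $\langle\Xi(s)H_l,u'\rangle=\int e^{i\xi\cdot s}dm_l(\xi)$, with a measure $m_l$ of total variation at most $\|H_l\|\|u'\|$. Finally,
$$\sum_q\left|\int A_1(s)e^{i(q+l+\xi)\cdot s}ds\right|\ll1$$
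uniformly in $l$ and $\xi$. The lemma follows.

**4.3. The matching vectors.** Let $\mathfrak p_a=\{X\in\mathfrak g:aX=0\}$. Put
$$\mathcal E_a(w)=\sum_X\|(\hat X-\operatorname{tr}Z_0X)w\|^2,$$
where $X$ runs over an orthonormal basis of $\mathfrak p_a$.

**LEMMA 4.2.** *If $C_0$ is large enough, then every unit vector $v\in\mathcal S$ satisfies*
$$\sum_{q\in Q}\|\Psi(v,f_{a,q})\|^2\gg\mathcal M,\qquad\sum_{q\in Q}\mathcal E_a(\Psi(v,f_{a,q}))\ll R^4\mathcal M .$$

*Proof.* Consider the tensor product of $U(\mathfrak g_{\mathbf C})$ with the algebra generated by the operators $x_j\partial_k$, filtered by total degree. Its symbols are polynomials in $Z$ and in the entries of the matrix $\xi x$, where $\xi$ is a column. The symbols of $\hat X\otimes1$ and $1\otimes\hat X$ are $\operatorname{tr}(ZX)$ and $\operatorname{tr}(\xi xX)$.

By the first fundamental theorem of invariant theory [P], the $G$-invariant symbols are generated by the $\operatorname{tr}Z^l$ and the $xZ^m\xi$. We have
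$$\frac{\det(z-Z-\xi x)}{\det(z-Z)}=1-\sum_{m\ge0}\frac{xZ^m\xi}{z^{m+1}}.\tag{4.8}$$
So they are also generated by the coefficients of the characteristic polynomials of $Z$ and of $Z+\xi x$.

These coefficients are the symbols of central elements of $U(\mathfrak g_{\mathbf C})$, acting on the first factor and diagonally, respectively. By (4.5), composing $\Psi$ with such an element of degree $l$ multiplies $\Psi$ by a scalar. Up to $O(T^{l-1})$, this scalar is the corresponding coefficient of $\prod(z-\lambda_k)$ or of $\prod(z-\lambda'_k)$. By induction on the degree, every invariant element is a polynomial in these central elements, of no larger total degree.

We apply this, for $0\le m<n$, to the invariant element
$$H_m=\sum_{j,k}\widehat{(Z^m)_{jk}}\otimes\hat E_{jk},$$
whose symbol is $xZ^m\xi$. Comparing (4.8) with (3.1) we get
$$\Psi\circ H_m=\Big(\sum_jr_j\lambda_j^m+O(T^m)\Big)\Psi.\tag{4.9}$$

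On the other hand, (3.2) gives
$$\hat E_{jk}f_{a,q}=Rq_k\frac{x_j}{x_k}f_{a,q}+Rf^{A'}_{a,q},$$
with an amplitude $A'$ independent of $q$. Together with (4.2) this shows that
$$H_m(v\otimes f_{a,q})-\Big(\sum_jRq_j\lambda_j^m\Big)v\otimes f_{a,q}$$
is a linear combination of $O(1)$ tensors $v_1\otimes f_{a,q}^{A'}$, with coefficients $O(T^m(R+|q|))$. Here the $v_1$ are localized and the pairs $(v_1,A')$ do not depend on $q$.

By (1.1) the Vandermonde matrix $((\lambda_j/T)^m)$ has a bounded inverse. So (4.9) implies
$$|Rq-r|\,\|\Psi(v,f_{a,q})\|\ll(R+|q|)\sum_{(v_1,A')}\|\Psi(v_1,f^{A'}_{a,q})\|,$$
where we include $v\otimes f_{a,q}$ among the tensors on the right. For $q\notin Q$ we have $R+|q|\ll|Rq-r|/C_0$. By (4.7) these $q$ contribute $O(\mathcal M/C_0^2)$ to $\sum_q\|\Psi(v,f_{a,q})\|^2$. This proves the first statement.

Now let $X\in\mathfrak p_a$ have norm $1$. Then $xX=(x-a)X$ is $1/R$ times a function of $s$ with bounded derivatives. So $\hat Xf_{a,q}$ is a combination of $O(1)$ functions $f_{a,q}^{A'}$, with $A'$ independent of $q$ and coefficients $O(1+|q|)$. For $q\in Q$ these coefficients are $O(R^2)$. The second statement follows from (4.5), (4.2) and (4.7).

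**LEMMA 4.3.** *Let $M\ge1$ be fixed. For every $a\in[1,2]^n$ there is a subspace $\mathcal S'_a\subset\pi'$ of dimension $O_M(R^d)$ such that every smooth $w\in\pi'$ satisfies*
$$\operatorname{dist}(w,\mathcal S_a')^2\ll M^{-2}R^{-4}\left(\mathcal E_a(w)+\|w\|^2\right),$$
*with an implied constant independent of $M$.*

*Proof.* We begin with a statement on matrices. Let $Z$ be real, and assume that $n_yZn_y^{-1}$ is upper triangular with diagonal $Z_0$. We claim that
$$\max_{X\in\mathfrak p_a,\ |X|=1}|\operatorname{tr}(Z-Z_0)X|\gg T\min(1,|y|).\tag{4.10}$$
Write the left side as $\delta T$. We may assume that $\delta$ is small.

The annihilator of $\mathfrak p_a$ consists of the matrices $\xi a$ with $\xi$ a column. So $Z=Z_1+\xi a$ with $Z_1=Z_0+O(\delta T)$. For each $j$,
$$0=\det(\lambda_j-Z)=\det(\lambda_j-Z_1)-a\operatorname{adj}(\lambda_j-Z_1)\,\xi .$$
This gives
$$a_j\xi_j\prod_{k\ne j}(\lambda_j-\lambda_k)\ll\delta T^n+\delta T^{n-1}|\xi|.$$
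Hence $\xi\ll\delta T$ and $Z=Z_0+O(\delta T)$.

The eigenvalues are well separated, so $Z=h^{-1}Z_0h$ with $h=1+O(\delta)$. Also $n_yZn_y^{-1}=uZ_0u^{-1}$ with $u\in N$. Therefore $u^{-1}n_yh^{-1}$ is diagonal, and $n_y$ is the lower unipotent factor in the triangular decomposition of $h$. Thus $y\ll\delta$, which proves (4.10).

Now let $v=J_a^{-1}w\in L^2(\mathbf R^d)$. By (2.1), $v$ lies in the domain of $\hat X$ for $X\in\mathfrak p_a$, and $\mathcal E_a(v)=\mathcal E_a(w)$. Formula (4.1) holds for $v$ in the sense of distributions.

The fields $\partial_X$ with $X\in\mathfrak p_a$ span the tangent space at $y$ when $an_y^{-1}\mathfrak b=\mathbf R^n$, that is, when $(an_y^{-1})_1\ne0$. This holds on an open set of full measure, where $v$ consequently has locally square integrable first derivatives. It holds uniformly on a fixed small ball $|y|\le c_1$.

At almost every $y$ with $v(y)\ne0$ we can therefore define a real matrix $Z$ by
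$$\operatorname{tr}(ZX)=\operatorname{Re}\frac{\hat Xv(y)}{v(y)}\qquad(X\in\mathfrak g).$$
Taking $X\in n_y^{-1}\mathfrak bn_y$ in (4.1) shows that $Z$ satisfies the hypothesis of (4.10). Multiplying (4.10) by $|v(y)|$, squaring and integrating, we get
$$T^2\int\min(1,|y|)^2|v|^2\,dy\ll\mathcal E_a(w).\tag{4.11}$$
For $|y|\le c_1$, formula (4.1) gives $|\nabla v|\ll\sum_X|(\hat X-\operatorname{tr}Z_0X)v|+(1+T|y|)|v|$, the sum being over our basis of $\mathfrak p_a$. So by (4.11),
$$\int_{|y|\le c_1}|\nabla v|^2dy\ll\mathcal E_a(w)+\|w\|^2.\tag{4.12}$$

Divide the cube $|y|_\infty\le M/R$ into $\lceil M^2R\rceil^d$ equal cubes. Their side is at most $2/(MR^2)$. Let $\mathcal S'_a$ be the image under $J_a$ of the span of their indicator functions. The lemma follows from (4.11) outside the large cube, and from (4.12) and Poincaré's inequality on the small cubes.

## 5. Proof of the theorem

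Apply (2.2) to $\hat D^{(\alpha)}v$ and $x^\alpha f$, where $f\in C_c^\infty(\mathbf R^n\setminus\{0\})$, and sum over $\alpha$. By Lemma 2.1 this inserts the factor $\kappa\det g$ into the inner integral on the right. That integral then converges absolutely for $\operatorname{Re}s>0$, by Lemma 2.1 and the Cauchy–Schwarz inequality. Continuing to $s=1/2$ we obtain
$$c_n\kappa\,L(1/2,\pi\times\tilde\pi')\,\langle\Psi(v,f),v'\rangle=\sum_\alpha\int_{\mathcal X}\varphi_{\hat D^{(\alpha)}v}\,\overline{\varphi_{v'}}\,E(g,x^\alpha f,1/2)\,dg.\tag{5.1}$$
Cusp forms decay rapidly and $E$ has moderate growth. So by (2.3), the identity (5.1) extends to every $v'$ in the Hilbert space $\pi'$.

By (4.2) the vectors $T^{-d}\hat D^{(\alpha)}v_k$ satisfy the hypothesis of Lemma 2.2. We combine that lemma, for $\sigma=1+\epsilon$ and $\sigma=4$, with Lemma 3.1. It follows that there is an $a\in[1,2]^n$ with
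$$\sum_\alpha\sum_k\int_{\mathcal X}E_a^*(g)^2\,|\varphi_{\hat D^{(\alpha)}v_k}(g)|^2dg\ll R^dT^{2d+\epsilon}.\tag{5.2}$$
We fix this $a$.

Put $w_{k,q}=\Psi(v_k,f_{a,q})$, and let $\Pi$ be the orthogonal projection onto $\mathcal S'_a$. If $M$ is a large enough constant, then Lemmas 4.2 and 4.3 and (4.7) give
$$\sum_k\sum_{q\in Q}\|\Pi w_{k,q}\|^2\gg R^d\mathcal M.\tag{5.3}$$

We use (5.1) with $v=v_k$, $f=f_{a,q}$, $v'=\Pi w_{k,q}$, and sum over $k$ and $q\in Q$. Let $\{e\}$ be an orthonormal basis of $\mathcal S'_a$, and put
$$u_{g,\alpha}=\sum_k\overline{\varphi_{\hat D^{(\alpha)}v_k}(g)}\,v_k\in\mathcal S,\qquad u'_g=\sum_e\overline{\varphi_e(g)}\,e .$$
Then $\varphi_{\Pi w}(g)=\langle w,u'_g\rangle$, and so
$$\sum_k\varphi_{\hat D^{(\alpha)}v_k}(g)\,\overline{\varphi_{\Pi w_{k,q}}(g)}=\overline{\langle\Psi(u_{g,\alpha},f_{a,q}),u'_g\rangle}.$$
By (5.3) and Lemma 4.1,
$$|L(1/2,\pi\times\tilde\pi')|\,R^d\mathcal M\ll\mathcal M^{1/2}\sum_\alpha\int_{\mathcal X}E^*_a(g)\,\|u_{g,\alpha}\|\,\|u'_g\|\,dg .$$

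By (2.3) we have $\int_{\mathcal X}\|u'_g\|^2dg\ll R^dT^\epsilon$. The Cauchy–Schwarz inequality and (5.2) now bound the right side by $\mathcal M^{1/2}R^dT^{d+\epsilon}$. Therefore
$$L(1/2,\pi\times\tilde\pi')\ll T^{d+\epsilon}\mathcal M^{-1/2}=T^{\frac d2+\frac n6+\epsilon}=T^{\frac{n^2}4-\frac n{12}+\epsilon}.$$
Theorem 1.1 is proved.

## 6. Proof of the unitary theorem

We use the notations of Section 1.5. The twist by $\det^b$ changes $\varphi_v$ and $\theta_f$ by opposite phases under $K$, so we ignore it. Let $\mathbf T\subset K$ be the diagonal torus. By Weyl's formula, $\dim V_\lambda\asymp\dim V_\mu\asymp T^d$.

**6.1. Vectors near the highest weight.** Let $\mathcal S(J)\subset V_\lambda$ be the span of the vectors of those weights $\beta$ for which $\lambda-\beta$ has height at most $J$. Put $\mathcal S=\mathcal S(R)$.

By the Poincaré–Birkhoff–Witt theorem, $\dim\mathcal S(J)\ll J^d$ for $J\ge1$. Up to height $cT$ the representation $V_\lambda$ agrees with the Verma module, so $\dim\mathcal S\asymp R^d$.

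For a real symmetric matrix $Y$ with eigenvalues $y_1\ge\dots\ge y_n$, put
$$\Delta_Y=\sum_{j,k}(E_{jk}-Y_{jk})^*(E_{jk}-Y_{jk}).$$
This operator is conjugate under $K$ to $\Delta_{\operatorname{diag}(y)}$. By the formula for the Casimir eigenvalue, the latter acts on the vectors of weight $\beta$ in $V_\mu$ by
$$|\mu-y|^2+\sum_{j<k}(\mu_j-\mu_k)+2\,y\cdot(\mu-\beta).\tag{6.1}$$
All three terms are nonnegative. The same formula for $V_\lambda$, with $y=\lambda$, gives
$$\|(E_{jk}-\lambda_j\delta_{jk})v\|^2\ll TJ\|v\|^2\qquad(v\in\mathcal S(J),\ J\ge1).\tag{6.2}$$

**6.2. The matching vectors.** Let $e_m$, $m\in\mathbf Z_{\ge0}^n$, be the orthonormal monomial basis of $\mathcal F$. Then $E_{jk}=a_j^*a_k$, with the usual annihilation operators $a_k$. For $q\in\mathbf Z^n_{\ge0}$ put
$$f_q=R^{-n/2}\sum_m\prod_j\eta(m_j/R-q_j)\,e_m .$$
Define $r$ by (3.1) with $\mu$ in place of $\lambda'$. By (1.2) the $r_j$ are positive, and $r_j\asymp T$. Define $Q$ as in Section 3.

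**LEMMA 6.1.** *If $C_0$ is large enough, there is an orthogonal projection $\Pi$ on $V_\mu$ of rank $O(R^d)$ such that every unit weight vector $v\in\mathcal S$ satisfies*
$$\sum_{q\in Q}\|\Pi\Psi(v,f_q)\|^2\asymp\sum_q\|\Psi(v,f_q)\|^2\asymp R^{-n}.$$

*Proof.* By Schur's lemma, $\sum_m\|\Psi(v,e_m)\|^2=\|v\|^2\dim V_\mu/\dim V_\lambda$ for every $v$. If $v$ is a weight vector, the vectors $\Psi(v,e_m)$ have different weights and so are orthogonal. Hence $w_q:=\Psi(v,f_q)$ satisfies $\sum_q\|w_q\|^2\asymp R^{-n}$.

The same argument gives the upper bound $O(R^{-n}\|v\|^2)$ for any weight vector $v$, and with $f_q$ replaced by any vector whose coefficients are $O(R^{-n/2})$ and supported on $m=Rq+O(R)$.

Only $|q|\ll R^2$ contributes, because $\Psi(v,e_m)=0$ unless $\sum m_j=\sum(\mu_j-\lambda_j)$. For such $q$ the coefficients of $(E_{jk}-R\sqrt{q_jq_k})f_q$ are
$$\ll R^{-n/2}\left(T/R+\sqrt{TR}\right)\ll R^{2-n/2}.$$
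Let $Y_q$ have entries $\lambda_j\delta_{jk}+R\sqrt{q_jq_k}$. The Leibniz rule and (6.2) give
$$\sum_q\langle\Delta_{Y_q}w_q,w_q\rangle\ll R^{4-n}.\tag{6.3}$$

By (6.1) and (6.3), at least half of $\sum\|w_q\|^2$ comes from those $q$ for which the eigenvalues of $Y_q$ are $\mu+O(R^2)$. By (4.8), the numbers $Rq_j$ are given by (3.1) with these eigenvalues in place of $\lambda'$. So such $q$ lie in $Q$ if $C_0$ is large.

The matrix $Y$ with entries $\lambda_j\delta_{jk}+\sqrt{r_jr_k}$ has eigenvalues $\mu$, and $Y_q=Y+O(R^2)$ for $q\in Q$. So (6.3) holds with $Y$ in place of $Y_q$ when the sum is restricted to $Q$.

Let $\Pi$ project onto the eigenvectors of $\Delta_Y$ with eigenvalue at most $MR^4$, where $M$ is a large constant. By (6.1) these correspond to weights with $\mu-\beta$ of height $O(R)$, so the rank is $O(R^d)$. Finally $\sum_{q\in Q}\|w_q-\Pi w_q\|^2\ll R^{-n}/M$. The lemma is proved.

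**6.3. The theta function.** Realize $\mathcal F$ as $L^2(\mathbf R^n)$, with the $e_m$ as Hermite functions. For $\ell\in\mathbf C^n$ let $\varrho(\ell)$ be the Heisenberg operator that shifts position by $\operatorname{Re}\ell$ and momentum by $\operatorname{Im}\ell$. Conjugation by $k\in K$ takes $\varrho(\ell)$ to $\varrho(k\ell)$.

Fix a compact open set $\Omega\subset\mathbf G(\mathbf A_f)$ with $\mathbf G(\mathbf A)=\mathbf G(\mathbf Q)K\Omega$. Only finitely many translates of $\Phi$ by $\Omega$ occur. So for $g_0\in\Omega$, in the Schrödinger model of a rational polarization, $\theta_f(g_0)$ is a bounded combination of sums of $f$ over finitely many cosets of a fixed lattice. The identity (3.5), applied to each coset, gives a fixed lattice $\Lambda_0\subset\mathbf C^n$ such that
$$|\theta_f(kg_0)|^2\ll\sum_{\ell\in k^{-1}\Lambda_0}|\langle\varrho(\ell)f,f\rangle|\qquad(k\in K,\ g_0\in\Omega).\tag{6.4}$$
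This inequality does not depend on the model.

Let $q\in Q$, so that $Rq_j\asymp T$. Consider the vectors with coefficients $R^{-n/2}A(m/R-q)$, where $A$ has bounded support and bounded derivatives. In one variable, $(af)(m)=\sqrt{m+1}f(m+1)$ and $(a^*f)(m)=\sqrt mf(m-1)$. By Taylor's formula this class of vectors is therefore preserved by
$$R^{1/2}\left(a_j+a_j^*-2\sqrt{Rq_j}\right)\qquad\text{and}\qquad R^{-1/2}(a_j-a_j^*).$$
Hence $f_q$ is concentrated, with all moments bounded, at scale $R^{-1/2}$ in position and $R^{1/2}$ in momentum. By (6.4),
$$\max_{q\in Q}|\theta_{f_q}(kg_0)|^2\ll\Theta(k):=\sum_{\ell\in k^{-1}\Lambda_0}\left(1+R^{1/2}|\operatorname{Re}\ell|+R^{-1/2}|\operatorname{Im}\ell|\right)^{-4n}.\tag{6.5}$$

The function $\Theta$ has the properties
$$\Theta(kh)\asymp\Theta(k)\quad\text{for }h=1+O(1/R),\qquad\qquad\int_{\mathbf T}\Theta(kt)\,dt\ll1.\tag{6.6}$$
The first holds term by term. For the second, the average over $\mathbf T$ of one term is
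$$\ll\prod_j(1+R^{1/2}|\ell_j|)^{-1}(1+R^{-1/2}|\ell_j|)^{-2}.$$
There are $O(\prod(1+S_j)^2)$ lattice points with $|\ell_j|\le S_j$ for all $j$. It remains to note that the sum of $(1+S)^2(R^{1/2}S)^{-1}(1+R^{-1/2}S)^{-2}$ over dyadic $S\ge R^{-1/2}$ is bounded.

**LEMMA 6.2.** *For every $v\in\mathcal S$,*
$$\mathcal H(v):=\int_K\int_\Omega\Theta(k)\,|\varphi_v(kg_0)|^2\,dg_0\,dk\ll\|v\|^2 .$$

*Proof.* If $v\in V_\lambda$ is a weight vector, then $|\varphi_v|$ is $\mathbf T$-invariant and the bound follows from (6.6). So the Hermitian form $\mathcal H$ has trace $O(J^d)$ on $\mathcal S(J)$ and trace $O(T^d)$ on $V_\lambda$.

Let $v\in\mathcal S$ be any unit vector. Let $\Sigma$ be the average of the rank one projections onto $hv$, over the ball of radius $1/R$ about $1\in K$. By (6.6), $\mathcal H(v)\asymp\operatorname{tr}(\mathcal H\Sigma)$. It is therefore enough to prove two things:

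(a) each $hv$ lies within $O(2^{-R})$ of $\mathcal S(C_1R)$, for a constant $C_1$;

(b) $\|\Sigma\|\ll R^{-d}$.

To prove (a), write $h=\exp X$ with $X\ll1/R$, and expand $\exp(X-\sum\lambda_jX_{jj})v$ in its Taylor series. The $l$-th term lies in $\mathcal S(R+nl)$. By (6.2) its norm is at most $(C_2R(R+nl))^{l/2}/l!$ for a constant $C_2$. This is less than $2^{-l}$ once $l$ exceeds a large multiple of $R$.

To prove (b), we majorize the uniform measure on the ball by a constant times the heat kernel of $K$ at time $R^{-2}$. Decompose $\operatorname{End}V_\lambda$ into orthogonal irreducible subspaces $\sigma$, with Laplace eigenvalues $c_\sigma$. For a unit vector $u$ we get
$$\langle\Sigma u,u\rangle\ll\sum_\sigma e^{-c_\sigma/R^2}\,\|\operatorname{pr}_\sigma(vv^*)\|\,\|\operatorname{pr}_\sigma(uu^*)\| .$$
If $\{A_l\}$ is an orthonormal basis of $\sigma$, then $\sum A_l^*A_l$ is the scalar $\dim\sigma/\dim V_\lambda$, by Schur's lemma. Hence each of the two norms is at most $(\dim\sigma/\dim V_\lambda)^{1/2}$.

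The multiplicity of a representation in $\operatorname{End}V_\lambda$ is at most the dimension of its zero weight space [P-R-V]. So the sum is at most $(\dim V_\lambda)^{-1}$ times the heat trace at time $R^{-2}$ of the $2d$-dimensional manifold $K/\mathbf T$. This is $\ll T^{-d}R^{2d}=R^{-d}$. The lemma is proved.

**6.4. End of the proof.** For $u\in\mathcal S$ put $\mathcal Q(u)=\sum_{q\in Q}\|\Psi(u,f_q)\|^2$. By Lemma 6.1 this form has trace $O(R^{d-n})$. The weights occurring in $\Psi(u,f_q)$ are $\lambda+Rq+O(R)$, so each weight occurs for $O(1)$ values of $q$. Hence
$$\sum_{q\in Q}|\langle\Psi(u,f_q),u'\rangle|\ll\mathcal Q(u)^{1/2}\|u'\|\qquad(u'\in V_\mu).\tag{6.7}$$

Sum (1.3), with $f=f_q$ and $v'=\Pi\Psi(v,f_q)$, over $q\in Q$ and over an orthonormal basis of weight vectors $v$ of $\mathcal S$. As in Section 5, put $u_g=\sum_v\overline{\varphi_v(g)}v$ and $u'_g=\sum_e\overline{\varphi_e(g)}e$, where $e$ runs over an orthonormal basis of the image of $\Pi$. Lemma 6.1 and (6.7) give
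$$|\gamma(\pi,\pi')|\,R^{d-n}\ll\int\max_{q\in Q}|\theta_{f_q}(g)|\ \mathcal Q(u_g)^{1/2}\,\|u'_g\|\,dg .$$

We have $\int\|u_g'\|^2dg\ll R^d$. If $\mathcal Q$ has eigenvalues $\kappa_l$ with orthonormal eigenvectors $u_l\in\mathcal S$, then $\mathcal Q(u_g)=\sum_l\kappa_l|\varphi_{u_l}(g)|^2$. By (6.5) and Lemma 6.2,
$$\int\max_{q\in Q}|\theta_{f_q}(g)|^2\,\mathcal Q(u_g)\,dg\ll\sum_l\kappa_l\ll R^{d-n}.$$
The Cauchy–Schwarz inequality gives $\gamma(\pi,\pi')\ll R^{n/2}=T^{n/6}$. Theorem 1.2 is proved.

## Important notations

| Notation | Section |
|---|---|
| $d$, $R$, $\lambda_j$, $\lambda_j'$, Condition $G_T$ | 1.2 |
| $V_\lambda$, $\mathcal F$, $\gamma(\pi,\pi')$ | 1.5 |
| $\mathcal X$, $G_x$, $W_v$, $\varphi_v$, $J_x$, $E(g,f,s)$ | 2.1 |
| $\hat p$, $D_x$, $D^{(\alpha)}$ | 2.2 |
| $\operatorname{ht}(g)$, $\mathcal N(\rho)$ | 2.3 |
| $r$, $Q$, $\eta$, $f_{a,q}$, $E_a^*$ | 3 |
| $Z_0$, $v_k$ | 4.1 |
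| $\mathcal S$ | 4.1, 6.1 |
| $\Psi$ | 1.5, 4.2 |
| $U_x$, $\mathcal M$ | 4.2 |
| $\mathfrak p_a$, $\mathcal E_a$, $\mathcal S'_a$ | 4.3 |
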